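# A NOTE ON ABSOLUTE CONTINUITY OF PLANAR SELF-AFFINE MEASURES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Under a mild Diophantine condition, a strongly irreducible, non-conformal self-affine measure in the plane is shown to have a density in $L^q$, $q>1$, as soon as its entropy exceeds the rate of area contraction. The conclusion survives all small perturbations. The proof uses the Gurov-Reshetnyak inequality with a constant close to 2.

In what follows, a *system* is a finite family of invertible maps $S_i(x)=A_ix+b_i$ of $\mathbb R^2$ with $\|A_i\|<1$, together with probabilities $p_i>0$. Its self-affine measure is the probability measure $\nu=\sum p_iS_i\nu$. For a word $w$ we write $S_w,A_w,p_w$ for the corresponding products. Affine maps are regarded as $3\times3$ matrices. Let $\omega_1,\omega_2,\dots$ be independent letters with law $(p_i)$, and put

$$g_n=S_{\omega_1}\cdots S_{\omega_n},\qquad h=\inf_n\frac{H(g_n)}n,\qquad \chi=-\sum p_i\log|\det A_i|.$$

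Here $H$ is Shannon entropy, and $I$ will denote mutual information. If the $S_i$ generate a free semigroup, then $h=-\sum p_i\log p_i$.

**Definition 1.** A system is *nondegenerate* if the $S_i$ have no common fixed point, and the $A_i$ neither preserve a finite union of lines nor are simultaneously conjugate to similarities. It is *Diophantine* if, for some $c>0$ and infinitely many $n$, distinct values of $g_n$ are at least $c^n$ apart.

By Liouville's inequality, a system whose maps have algebraic coefficients is Diophantine.

When $h<\chi$ the measure $\nu$ is singular, and the problem is to decide whether $h>\chi$ makes it absolutely continuous. If $\|A_i\|<1/2$ and $-\sum p_i\log p_i>\chi$, it is so for almost all translations $b_i$ [13], but that argument says nothing about a given system. Extending [2], Hochman and Rapaport [12] computed $\dim\nu$ for nondegenerate, exponentially separated systems. Their formula gives $\dim\nu=2$ for $h>\chi$. To our knowledge, absolute continuity in this setting has remained open. For similarities, sufficient conditions are given in [14], and Kittle and Kogler [15] recently used a reverse Hölder inequality to show that a density, if it exists, lies in some $L^q$, $q>1$.

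Here we solve the problem under the hypotheses of [12], and we also allow exact overlaps.

**Theorem 1.** *Let the system be nondegenerate.*

(i) *Suppose that it is Diophantine and $h>\chi$. Then there is $q>1$ such that the self-affine measures of this system and of all sufficiently close systems have densities, uniformly bounded in $L^q$.*

(ii) *If $h<\chi$, then $\nu$ is singular.*

Part (ii) is known and is included for comparison.

**Corollary.** (a) *For a fixed number of maps, the systems with an absolutely continuous measure contain an open dense subset of $\{-\sum p_i\log p_i>\chi\}$.*

(b) *If a nondegenerate Diophantine system generates a free semigroup and $\sum|\det A_i|>1$, then its attractor has positive area.*

*Proof.* In a degenerate system either the $S_i$ share a fixed point, or the $A_i$ share an eigenvector in the space of quadratic forms. So degenerate systems lie in a proper algebraic set. The field $\mathbb Q(\sqrt2)$ is dense in $\mathbb R^2$ under its two embeddings. Hence any system can be approximated by a nondegenerate one over this field whose conjugate maps send a disc onto disjoint subsets of itself. Such a system is free and Diophantine, which gives (a). For (b), take $p_i$ proportional to $|\det A_i|$. □

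Fix a closed disc $D$, centred at $0$, which every $S_i$ maps into its interior.

**Definition 2.** For $f\ge0$ on $D$ with mean value $f_D>0$, the *Gurov-Reshetnyak ratio* is

$$\varepsilon(f)=\frac1{f_D|D|}\int_D|f-f_D|=2-\frac2{f_D|D|}\int_D\min(f,f_D).$$

Korenovskyy, Lerner and Stokolos observed that any bound below the trivial value 2 is useful. Their result, applied to Lebesgue measure restricted to $D$, reads as follows.

**Gurov-Reshetnyak Lemma** [16, Theorem 1(i)]. *If $\varepsilon(f)\le\varepsilon<\lambda<2$, then*

$$|\{x\in D:f(x)>(1-\varepsilon/\lambda)f_D\}|\ge(1-\lambda/2)|D|.$$

Thus, in estimating the $L^q$ norms of approximations $u$ to $\nu$, we need only deal with those for which $\varepsilon(u^q)$ is arbitrarily close to 2. This leaves room for a compactness argument.

We recall some facts about random matrices, due to Furstenberg and Guivarc'h (see [4, 5]). From now on the system is nondegenerate. The constants $c,C>0$ depend only on it, unless the context says otherwise.

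Let $B_n$ be the linear part of $g_n$, with singular values $\sigma_1(B_n)\ge\sigma_2(B_n)$. Almost surely $-n^{-1}\log\sigma_j(B_n)\to\chi_j$, where $0<\chi_1<\chi_2$ and $\chi_1+\chi_2=\chi$. The major axis of $B_nD$ tends to a random line $\xi\in\mathbb P^1$. Its law $\kappa$ is the only stationary measure on $\mathbb P^1$, and $B_n\kappa\to\delta_\xi$. For some $\beta>0$, both $\kappa$ and the stationary measure $\kappa^*$ of the transposed matrices give mass at most $Cr^\beta$ to arcs of length $r$. Representing lines by unit vectors, we deduce that for every invertible $A$,

$$\mathbb E\log\frac{\|A\|}{|A\xi|}\le C.\tag{1}$$

Let $X=\lim g_n(0)$, which has law $\nu$, and let $Z=(X,\xi)$. Affine maps act on pairs (point, direction). We have $Z=g_nZ_n$, where $Z_n=(X_n,\xi_n)$ is a copy of $Z$ independent of $\omega_1,\dots,\omega_n$. If $M$ is a stationary measure on $D\times\mathbb P^1$, then $g_nM\to\delta_Z$, so $M$ is the law of $Z$.

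Put $h_X=I(\omega_1;X)$ and $h_Z=I(\omega_1;Z)$. By the chain rule,

$$I(\omega_1\dots\omega_n;X)=nh_X,\qquad I(\omega_1\dots\omega_n;Z)=I(g_n;Z)=nh_Z.\tag{2}$$

Hence $h_X\le h_Z\le h$, and $h_X=h_Z$ exactly when $\xi$ is almost surely a function of $X$. Two more results will be quoted.

**Ledrappier-Young Formula** [3, 8]. *The measure $\nu$ is exact dimensional, of dimension $\alpha$, say. Its orthogonal projection to $\kappa^*$-almost every line is exact dimensional, of a constant dimension $d$. Both $d$ and $\alpha-d$ lie in $[0,1]$, and*

$$h_X=\chi_1d+\chi_2(\alpha-d).\tag{3}$$

In particular $h_X\le\chi$, with equality exactly when $\alpha=2$. This proves Theorem 1(ii).

**Projection Theorem** ([6]; see [10, Theorem 1]). *Let $N_\delta$ denote the $\delta$-covering number. Given $0<\alpha<2$ and $\beta>0$, there is $s>0$ such that the following holds for small $\delta$. Suppose that $E$ lies in the unit disc, $N_\delta(E)\ge\delta^{-\alpha+s}$, and*

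$$N_\delta(E\cap B(x,r))\le\delta^{-s}r^\beta N_\delta(E)\qquad(x\in\mathbb R^2,\ r\ge\delta).$$

*Suppose that a probability measure on $\mathbb P^1$ gives mass at most $\delta^{-s}r^\beta$ to balls of radius $r\ge\delta$. Then, for all lines $V$ outside a set of measure $\delta^s$, every $E'\subset E$ with $N_\delta(E')\ge\delta^sN_\delta(E)$ satisfies $N_\delta(\mathrm{proj}_VE')\ge\delta^{-\alpha/2-s}$.*

It was shown in [12] that $\xi$ is a function of $X$ when $\dim\nu<2$. Our next result implies the same for every singular $\nu$.

**Theorem 2.** *If the system is nondegenerate and $\xi$ is not a function of $X$, then the conclusion of Theorem 1(i) holds.*

**Remark.** No separation is assumed here. Regularity was obtained from transversal directions by Tsujii [19], and through cones of frequencies in [1]. Those works require a quantitative amount of transversality, whereas any amount suffices in Theorem 2. The passage to a measure on frequency directions in Lemma 2 is modelled on the classical proof of relative property (T) for $SL_2(\mathbb R)\ltimes\mathbb R^2$.

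The first lemma is essentially the result of [12] just mentioned. We prove it to make plain that separation is not needed.

**Lemma 1.** *If $\xi$ is not a function of $X$, then $h_X=\chi$.*

*Proof.* Let $m(x)$ be the largest mass of an atom of the law of $\xi$ given $X=x$, attained at a measurably chosen line $\ell(x)$. The martingale $\mathbb P(\xi=\ell(X)\mid X,\omega_1,\dots,\omega_n)$ is at most $m(X_n)$ and has the same mean, so it equals $m(X_n)$. It converges to an indicator. A convergent stationary ergodic sequence is constant, so $m\equiv0$ or $m\equiv1$. The hypothesis leaves $m\equiv0$.

Take two sequences $\omega,\omega'$ that are conditionally independent given $X$, and let $w,w'$ be their first $n$ letters. Their directions $\xi,\xi'$ differ almost surely. Hence $S_wD\cap S_{w'}D$, which contains $X$, has diameter at most $e^{-n\chi_2+o(n)}$.

Let $Y_j$ be the dyadic square of side comparable to $e^{-n\chi_j}$ containing $X$. Then $H(Y_j)=\alpha n\chi_j+o(n)$, while $H(Y_1|w)$ and $H(Y_2|w,w')$ are $o(n)$. By conditional independence and (2),

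$$\alpha n(\chi_2-\chi_1)-o(n)\le I(X;w,w'|Y_1)\le2I(X;w|Y_1)=2n(h_X-\alpha\chi_1)+o(n).$$

Together with (3), this gives $d\le\alpha/2$.

If $\alpha=0$, then $h_X=0$. Then $S_i\nu=\nu$ for all $i$, and there is a common fixed point, which is excluded.

Suppose that $0<\alpha<2$. Rescale $D$ to the unit disc, assume $\beta\le\alpha$, and take $s$ from the Projection Theorem. By Egorov's theorem there is a set $E$ with $\nu(E)>1/2$ on which $r^{\alpha+s/4}\le\nu(B(x,r))\le r^{\alpha-s/4}$ for all small $r$. For Borel $E'\subset E$ and $r\ge\delta$,

$$N_\delta(E')\ge c\,\nu(E')\delta^{-\alpha+s/4},\qquad N_\delta(E\cap B(x,r))\le Cr^{\alpha-s/4}\delta^{-\alpha-s/4}.$$

So the theorem applies to $E$, to $\kappa^*$, and to all $E'$ with $\nu(E')\ge1/4$. But $d\le\alpha/2$. Hence for small $\delta$ and at least half of the lines $V$, some set of $\nu$-measure $3/4$ projects into at most $\delta^{-\alpha/2-s/2}$ intervals of length $\delta$. Its intersection with $E$ gives a contradiction. Thus $\alpha=2$. □

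For a function $\rho$ on $D$, extended by zero, put

$$\rho_w=|\det A_w|^{-1}\rho\circ S_w^{-1},\qquad P\rho=\sum p_i\rho_i.$$

The operator $P$ also acts on measures, and $P^j\lambda\to\nu$ weakly, uniformly over probability measures $\lambda$ on $D$. If $z$ has density $\rho$ and is independent of $\omega$, set

$$I_n(\rho)=I(\omega_1\dots\omega_n;g_nz)=\sum_{|w|=n}p_w\int\rho_w\log\frac{\rho_w}{P^n\rho}.$$

The chain rule gives $I_n(\rho)=\sum_{j=0}^{n-1}I_1(P^j\rho)$.

We use the defect measures of Gérard and Tartar [9, 18]. Let $F_k$ be supported in $D$ and tend weakly to zero in $L^2$. Then there is a measure $M$ on $D\times\mathbb P^1$ such that, along a subsequence,

$$\int|\widehat{\varphi F_k}(\zeta)|^2\psi(\zeta^\perp)\,d\zeta\to\int|\varphi|^2\psi\,dM$$

for all continuous $\varphi$ on $D$ and $\psi$ on $\mathbb P^1$.

The following properties are immediate from this formula. The first marginal of $M$ is $\lim|F_k|^2dx$. Multiplying $F_k$ by a continuous function $a$ multiplies $M$ by $|a|^2$. If invertible affine maps $T_k$ tend to an invertible $T$, then $|\det T_k|^{-1/2}F_k\circ T_k^{-1}$ has defect measure $TM$. Finally, if $G_k$ has defect measure $M'$, then in total variation

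$$\|M-M'\|\le\liminf\|F_k-G_k\|_2\,(\|F_k\|_2+\|G_k\|_2).\tag{4}$$

For (4), sum over fine partitions of unity $\sum\varphi_l^2=1$, $\sum\psi_m=1$, and use Cauchy-Schwarz and Plancherel.

**Lemma 2.** *Suppose that $\xi$ is not a function of $X$. Then there are $n$, $\varepsilon<2$ and a neighbourhood of the system such that, for each system in it and each probability density $\rho$ on $D$ with $\varepsilon(\rho)>\varepsilon$,*

$$I_n(\rho)\ge n\chi+1.$$

*Both sides are computed for the perturbed system.*

*Proof.* Suppose not, and fix $n$. By Lemma 1 there are systems tending to the given one, with operators $P_k$, and densities $\rho^k$ such that

$$\varepsilon(\rho^k)\to2,\qquad\limsup_k I_n(\rho^k)\le nh_X+1.$$

By Definition 2, $\rho^k\to0$ in measure, and so does $P_k^j\rho^k$ for each $j$. Hence the unit vectors $(P_k^j\rho^k)^{1/2}$ tend weakly to zero in $L^2$. Along a subsequence they have defect measures $M_j$, $0\le j\le n$. The first marginal of $M_j$ is $P^j\lambda$, where $\lambda=\lim\rho^kdx$.

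Let $r=(r_i)$ be a continuous, strictly positive probability vector on $D$, and put

$$L_r(\lambda)=\sum p_i\int\log\frac{r_i\circ S_i}{p_i}\,d\lambda.$$

Relative entropy dominates the squared Hellinger distance. So for any system and any density $\rho$,

$$I_1(\rho)-L_r(\rho)=\sum_i\int p_i\rho_i\log\frac{p_i\rho_i}{r_iP\rho}\ge\sum_i\big\|\sqrt{p_i\rho_i}-\sqrt{r_iP\rho}\big\|_2^2.$$

Apply this to $P_k^j\rho^k$, let $k\to\infty$, and use (4) and Cauchy-Schwarz. We get

$$nh_X+1\ge\sum_{j=0}^{n-1}\Big(L_r(P^j\lambda)+\frac14\Big(\sum_i\|p_iS_iM_j-r_iM_{j+1}\|\Big)^2\Big).\tag{5}$$

Let $\pi_i(x)=\mathbb P(\omega_1=i|X=x)$. Then $L_r(\nu)=h_X-e(r)$, where $e(r)=\int\sum\pi_i\log(\pi_i/r_i)\,d\nu$.

Now let $n\to\infty$, and let $M$ be a weak limit point of the averages $n^{-1}\sum_{j<n}M_j$. It does not depend on $r$, and its first marginal is $\nu$. By (5), convexity and lower semicontinuity,

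$$\sum_i\|p_iS_iM-r_iM\|\le2\sqrt{e(r)}.$$

Mixing $\pi$ with a small multiple of the uniform vector and using Lusin's theorem, we can let $e(r)\to0$ and $r\to\pi$ in $L^1(\nu)$. Therefore $p_iS_iM=\pi_iM$ for all $i$.

Summing over $i$ shows that $M$ is stationary, so it is the law of $Z$. The identity then says that $\mathbb P(\omega_1=i|Z)=\pi_i(X)$. Thus $h_Z=h_X$, contrary to the hypothesis. □

*Proof of Theorem 2.* Take $n$, $\varepsilon$ and a small neighbourhood from Lemma 2. The constants below are uniform in this neighbourhood. Let $1<q\le2$, let $u\ge0$ on $D$ satisfy $\|u\|_q=1$, and put $\rho=u^q$.

Suppose first that $\varepsilon(\rho)>\varepsilon$. With $t_w=\rho_w/P^n\rho$ we have $\sum p_wt_w=1$ and

$$\|P^nu\|_q^q=\int\Big(\sum_{|w|=n}p_w|\det A_w|^{1/q-1}t_w^{1/q}\Big)^qP^n\rho\,dx.$$

Keep $\rho$ fixed and regard the factor in front of $P^n\rho$ as a function of $q$. At $q=1$ it equals 1 and has derivative $-\sum p_wt_w\log(|\det A_w|t_w)$. Its second derivative is bounded on $[1,2]$ independently of $\rho$ and $x$, because $0\le t_w\le1/p_w$ and the inner sum is bounded away from zero. Hence

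$$\|P^nu\|_q^q\le1+(q-1)\big(n\chi-I_n(\rho)\big)+C(q-1)^2.$$

By Lemma 2 we can fix $q>1$, independently of $u$, so that the right side is at most 1.

Suppose next that $\varepsilon(\rho)\le\varepsilon$. By the Gurov-Reshetnyak Lemma, $u\ge c$ on a set of measure at least $c$. Thus $\|u\|_q\le C\|u\|_1$.

Since $P^n$ is bounded on $L^q$, in both cases

$$\|P^nu\|_q\le\max\big(\|u\|_q,\,C\|u\|_1\big).$$

The probability densities $P^{jn}(\mathbf 1_D/|D|)$ are therefore bounded in $L^q$. They converge weakly to the self-affine measure, and the theorem follows. □

It remains to show that $\xi$ cannot be a function of $X$ under the hypotheses of Theorem 1(i). As in [11, 12], we turn a surplus of entropy into smoothing. We do so by letting many independent blocks of different lengths act at one scale. For related arguments see [7, 14, 17].

Write $\tau_y$ for translation by $y$. For an invertible affine map $g$ put $|g|=\log\max(\|g\|,\|g^{-1}\|)$. Fix a maximal set of such maps with mutual distances $|f^{-1}g|>1$. Let $[g]$ be a Borel choice of a member of this set within distance 1 of $g$. Comparing left Haar measures, we see that a ball of radius $R$ contains at most $Ce^{CR}$ members. Consequently, if $g$ is random and $\tilde g$ is a function of a random variable $Y$, then

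$$H([g]\mid Y)\le C\big(1+\mathbb E|g^{-1}\tilde g|\big).\tag{6}$$

In particular, $H[g]$ changes by $O(1)$ when $g$ is multiplied on the left by any fixed map, or on the right by a random map of bounded size. Put $a_n=H[g_n]$.

**Lemma 3.** *For $m,n\ge1$,*

$$a_n\le nh_Z+C\log(n+1),\qquad H([g_n]\mid[g_{n+m}])\le C\log(m+1).$$

*Proof.* Let $\hat\sigma_j$ be $\sigma_j(B_n)$ rounded to an integer power of $e$. These numbers have entropy $O(\log(n+1))$. Put

$$\tilde g(y)=X+\hat\sigma_1y_1\xi+\hat\sigma_2y_2\xi^\perp.$$

The map $g_n^{-1}\tilde g$ sends $0$ into $D$. Its linear part has determinant comparable to 1 in modulus, and its columns have length at most $C\|B_n\|/|B_n\xi_n|$. By (1) and (6), $H([g_n]|Z)\le C\log(n+1)$. Now use (2).

For the second bound write $g_{n+m}=g_ng'$. Let $B'$ be the linear part of $g'$, and now let $\hat\sigma_j$ be its rounded singular values. Let $e_1,e_2$ be orthonormal vectors at which the linear part of $[g_{n+m}]$ attains its larger and smaller singular values. Put

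$$\tilde g(y)=[g_{n+m}]\big(y_1e_1/\hat\sigma_1+y_2e_2/\hat\sigma_2\big).$$

Again $g_n^{-1}\tilde g$ has bounded translation part and determinant comparable to 1 in modulus. Its first column is bounded, and its second has length at most

$$\frac{C\sigma_2(B_nB')}{\sigma_2(B_n)\sigma_2(B')}=\frac{C\|B_n\|\|B'\|}{\|B_nB'\|}\le C\,\frac{\|B_n\|}{|B_n\xi_n|}\,\frac{\|B'\|}{|B'\xi_{n+m}|}.$$

Apply (1) and (6) once more. □

**Lemma 4.** *Suppose that the system is Diophantine and $h>h_Z$. Then for arbitrarily small $s>0$ there are $n$ and a coupling $(\gamma,\gamma')$ of two copies of $g_n$ such that $\|\gamma^{-1}\gamma'-\mathrm{id}\|$ is always at most $s$, and is at least $cs$ with probability at least $c$.*

*Proof.* Take a large $n$ as in Definition 1. The map $Y=[g_n]^{-1}g_n$ ranges over a fixed compact set of invertible maps, which we view in $\mathbb R^6$. Let $U$ be independent and uniform on $[0,1]^6$. Let $Q_k$ be the dyadic cube of side $2^{-k}$ containing $Y+U$, and let $\mathcal F_k$ be generated by $[g_n]$, $U$ and $Q_k$.

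By Lemma 3, $H(g_n|\mathcal F_0)\ge cn$. By the Diophantine condition, $\mathcal F_k$ determines $g_n$ for $k\ge Cn$. Each term $H(Q_{k+1}|\mathcal F_k)$ is at most $6\log2$. So one with $k\ge c'n$ is at least $c'$.

For this $k$ let $\gamma=g_n$, and let $\gamma'$ be a conditionally independent copy given $\mathcal F_k$. Then $\|\gamma^{-1}\gamma'-\mathrm{id}\|$ is comparable to $\|Y-Y'\|$, which is at most $C2^{-k}$.

The entropy of a probability vector $(t_l)$ on 64 points is at most $C(1-\sum t_l^2)^{1/2}$. Hence $\mathbb P(Q_{k+1}\ne Q'_{k+1})\ge c''$. If these cubes differ and $\|Y-Y'\|\le t2^{-k}$, then $Y+U$ lies within $Ct2^{-k}$ of $\partial Q_{k+1}$. That event has probability $O(t)$. Choose $t$ to be a small constant and $s=C2^{-k}$. □

**Lemma 5.** *There is $L$ such that, for every affine map $V:\mathbb R^2\to\mathbb R^2$, every $x\in D$ and every invertible matrix $B$, some word $w$ of length at most $L$ satisfies*

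$$|(A_wB)^{-1}V(S_wx)|\ge c\|V\|\|B^{-1}\|.$$

*Here $\|V\|$ is the norm of the $2\times3$ matrix of coefficients of $V$.*

*Proof.* For a suitable unit vector $e$ we have $|B^{-1}y|\ge\|B^{-1}\||\langle y,e\rangle|$ for all $y$. By compactness it suffices to show that, if $\langle A_w^{-1}V(S_wx),e\rangle=0$ for all words $w$, then $V=0$.

This identity extends to the Zariski closure $G$ of the semigroup, which is a Lie group with finitely many components [4]. A proper nontrivial connected subgroup of $PSL_2(\mathbb R)$ determines a line, a pair of lines or a conformal structure, which its normalizer preserves. A finite subgroup of $PGL_2(\mathbb R)$ preserves a conformal structure. By nondegeneracy, the linear parts of $G$ therefore cover $PSL_2(\mathbb R)$. Taking commutators, they contain $SL_2(\mathbb R)$.

So $G$ contains the reflection $\iota$ in some point $x_0$. The map $S_i\iota S_i^{-1}\iota$ is translation by $2(S_ix_0-x_0)$, which is nonzero for some $i$. Being Zariski closed and irreducible on $\mathbb R^2$, the group $G$ then contains all translations.

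Applying the identity to $\tau_yS_w$, we find that all values of $V$ are orthogonal to all vectors $(A_w^{-1})^Te$. These span the plane, so $V=0$. □

**Lemma 6.** *Assume the hypotheses of Lemma 4. Let $r,\delta\in(0,1)$ and $K\in\mathbb N$. For all large $N$ one can realize $g_N$ on a probability space with a $\sigma$-algebra $\mathcal A$ so that, on an $\mathcal A$-event of probability at least $1-\delta$,*

$$g_N=\bar g\,\tau_{\eta t}\,\varphi,\qquad cr\le|t|\le Cr,\qquad\|\varphi-\mathrm{id}\|\le\delta.$$

*Here $\bar g$ and $t\in\mathbb R^2$ are $\mathcal A$-measurable, and given $\mathcal A$ the variable $\eta$ is binomial with parameters $K$ and $1/2$. The constants $c,C$ do not depend on $r,\delta,K$.*

*Proof.* We first choose a large $J$, and then $s_1\gg\dots\gg s_J$ from Lemma 4. Starting from the identity, we build a product $R$, with linear part $B$, by multiplying on the left. Stage $j$ has three steps.

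1. Append independent random maps $S_i$ until $s_j\|B^{-1}\|\ge r$.
2. Append a random word whose length is independent and uniform in $\{0,\dots,L\}$. Call the result $R_j$, and its linear part $B^{(j)}$.
3. Draw an independent pair $(\gamma_j,\gamma_j')$ from Lemma 4 with $s=s_j$, and append $\gamma_j$.

Each letter multiplies $\|B^{-1}\|$ by a factor between two constants greater than 1. So each stage has bounded length, and $s_j$ can be chosen so small that $s_j\|B^{-1}\|<r$ when stage $j$ begins. Then $s_j\|(B^{(j)})^{-1}\|\le Cr$. After stage $J$, append random letters up to total length $N$, and call the result $R_*$.

Take independent fair bits $\theta_j$, and replace $\gamma_j$ by $\gamma'_j$ whenever $\theta_j=1$. For fixed bits, each appended factor has, given the preceding choices, the law of a random word of its length. So the new product has the law of $g_N$. It equals

$$R_*\varphi_J^{\theta_J}\cdots\varphi_1^{\theta_1},\qquad\varphi_j=R_j^{-1}\gamma_j^{-1}\gamma_j'R_j.$$

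With $V_j=\gamma_j^{-1}\gamma_j'-\mathrm{id}$ we have $\varphi_j(y)=y+(B^{(j)})^{-1}V_j(R_jy)$. Thus $t_j=\varphi_j(0)$ satisfies

$$|t_j|\le Cr,\qquad\|\varphi_j-\tau_{t_j}\|\le Cr\|B^{(j)}\|.$$

The last quantity is as small as we wish when $s_1$ is small. By Lemmas 4 and 5, $|t_j|\ge cr$ with probability at least $c$, conditionally on the earlier stages.

Suppose $J$ is large in terms of $r,\delta,K$. By the pigeonhole principle, with probability at least $1-\delta$ there are then $K$ indices whose $t_j$ lie within $\delta/2K$ of one vector $t$ with $cr\le|t|\le Cr$. Select these indices without looking at the bits. Let $\eta$ be the sum of the selected bits, and let $\mathcal A$ be generated by all the other data. Put $\bar g=R_*\tau_y$, where $y=\sum\theta_jt_j$ over the unselected indices. For small $s_1$ this gives the required representation. □

*Proof of Theorem 1(i).* By Theorem 2 it is enough to rule out $h_Z=h_X$. Assume this equality. Then $h_Z\le\chi<h$, so Lemma 6 applies, and Lemma 3 gives

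$$a_m\le m\chi+o(m).\tag{7}$$

Let $T$ be independent and uniform on $[0,1]$. With $c,C$ from Lemma 6, put

$$b_m=\inf\{H[\tau_{Tv}g_m]:c\le|v|\le C\}.$$

We claim that for each $m$ and all sufficiently large $N$,

$$H([g_{N+m}]\mid[g_N])\ge b_m-C.\tag{8}$$

Write $g_{N+m}=g_Ng'$. Choose an integer $k\ge\max_{|w|=m}\|A_w^{-1}\|$. Apply Lemma 6 with $r=1/k$, and with $\delta$ so small that $\delta b_m\le1$ and $|g'^{-1}\varphi g'|\le1$. Write $\eta=k\eta_1+\eta_0$, where $0\le\eta_0<k$.

Condition on $\mathcal A$ and $\eta_1$, within the event of Lemma 6. Then $g_N$ is at bounded distance from the fixed map $\bar g\tau_{k\eta_1t}$, so the entropy of $[g_N]$ is at most $C$. The entropy of $[g_{N+m}]$ is at least $H[\tau_{\eta_0t}g']-C$.

As $K\to\infty$, the conditional law of $\eta_0$ tends in mean to the uniform law. The variable $[\tau_{\eta_0t}g']$ takes a number of values bounded in terms of $m$. So for large $K$ we may take $\eta_0$ uniform, at an average cost of at most 1. We may then write $\eta_0=\lfloor kT\rfloor$. By the choice of $k$, the map $\tau_{\eta_0t}g'$ is at bounded distance from $\tau_{Tkt}g'$. Since $c\le|kt|\le C$ and conditioning lowers entropy, (8) follows.

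By (8) and Lemma 3, $a_{N+m}-a_N\ge b_m-C\log(m+1)$ for all large $N$. Hence

$$b_m\le m\liminf_n\frac{a_n}n+C\log(m+1)\le a_m+o(m).$$

For a bounded random vector $W$ independent of $\omega$, put

$$\Theta(W)=H[\tau_Wg_m]-a_m=I(W;[\tau_Wg_m])+O(1).$$

Thus $\Theta\ge-C$, and we have found $v=v_m$ with $c\le|v|\le C$ and $\Theta(Tv)\le o(m)$.

We next obtain a second direction. Condition on $\omega_1$ and use $\tau_{Tv}S_i=S_i\tau_{TA_i^{-1}v}$. Changing $m$ by one alters the entropies by $O(1)$, so

$$\sum p_i\,\Theta(TA_i^{-1}v)\le\Theta(Tv)+C.$$

Hence $\Theta(TA_i^{-1}v)\le o(m)$ for every $i$. By irreducibility and compactness, some $v'=A_i^{-1}v$ satisfies $|\det(v,v')|\ge c$.

For independent $W_1,W_2$ and any $Y$ we have $I(W_1,W_2;Y)\le I(W_1;Y|W_2)+I(W_2;Y|W_1)$. It follows that $\Theta(W_1+W_2)\le\Theta(W_1)+\Theta(W_2)+C$. Take $W=Tv+T'v'$, with $T'$ an independent copy of $T$. This vector has density at most $C$. By (7), the variable $Y=[\tau_Wg_m]$ satisfies

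$$H(Y)\le m\chi+o(m).\tag{9}$$

We now bound $H(Y)$ from below. Given $g_m$, each value of $Y$ confines $W$ to a set of area at most $C|\det B_m|$. So $H(Y|g_m)\ge m\chi-C$.

The major axis of the linear part of $Y$ makes an angle at most $C\sigma_2(B_m)/|B_m\xi_m|$ with $\xi$. Since $\chi_1<\chi_2$, (1) shows that for large $m$ this angle is at most $e^{-cm}$ with probability at least $1/2$. If $Y$ and $\xi$ were independent, the same event would have probability at most $Ce^{-c\beta m}$. Therefore $I(g_m;Y)\ge I(\xi;Y)\ge c\beta m/2-C$, and

$$H(Y)=H(Y|g_m)+I(g_m;Y)\ge m\chi+c\beta m/2-C.$$

This contradicts (9) and completes the proof. □

The argument gives no explicit value of $q$ and does not cover the case $h=\chi$. The Diophantine condition enters only through Lemma 4. Separation hypotheses have recently been removed from the dimension formula on the line [17], and we do not know whether the same can be done in Theorem 1.
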